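\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ra}{\mathsf{a}}
\newcommand{\rb}{\mathsf{b}}
\newcommand{\rc}{\mathsf{c}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
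\DeclareMathOperator{\Ad}{Ad}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The degree $14$ $L$-function of $\Sp_4$]{A metaplectic integral for the degree $14$ $L$-function of $\Sp_4$ and bounds towards Ramanujan}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an integral representation for the degree $14$ $L$-function of a generic cusp form on $\Sp_4$. It uses an Eisenstein series on the double cover of $E_8$, induced from an exceptional representation. We deduce that the partial symmetric square $L$-function of a self-dual cusp form on $\GL_5$ is divisible by the Dedekind zeta function on $\Re(s)\geq1/2$, except possibly at real zeros of the latter. As an application, the exponent $7/64$ of Kim--Sarnak and Blomer--Brumley towards the Ramanujan--Selberg conjecture for $\GL_2$ is lowered to $13/120$, at every place of every number field.
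\end{abstract}

\maketitle

\section*{Introduction}
Let $F$ be a number field with ring of ad\`eles $\A$, and let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A)$. When an $L$-function of $\Pi$ has a pole at $s=1$, the Langlands conjectures predict that its quotient by the Dedekind zeta function $\zeta_F(s)$ is still holomorphic in the critical strip. For $L(s,\Pi\times\Pi^\vee)$ this is known when $n\leq4$, by Gelbart and Jacquet \cite{GJ} and Yang \cite{Yang}; see also \cite{JZ}. Integrals on exceptional groups aimed at this quotient were found by Ginzburg \cite{G1}, Bump and Ginzburg \cite{BG2}, and Ginzburg and Hundley \cite{GH}, for $n=3,4,5$ respectively.

If $\Pi$ is of orthogonal type, the pole lies in $L(s,\Pi,\Sym^2)$, and this smaller $L$-function should already be divisible by $\zeta_F(s)$. For $n\leq4$ the quotient can be studied through lifts from $\GL_2$. For instance, when $n=3$ it is the symmetric fourth power $L$-function, for which Ginzburg \cite{G2} gave an integral and Kim \cite{Kim} proved automorphy. When $n=5$ the quotient is an $L$-function of $\Sp_4$. It is attached to the $14$-dimensional representation $r$ of the dual group $\SO_5(\C)$, defined by $\Sym^2\C^5=r\oplus1$. It does not occur in the Langlands--Shahidi method, and to our knowledge neither its holomorphy nor an integral representation was known.

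We construct such an integral. Let $\pi$ be a globally generic cuspidal representation of $\Sp_4(\A)$, and let $\chi$ be the square of a unitary Hecke character. We take an Eisenstein series on the double cover of $E_8$, induced from the exceptional representation of Kazhdan and Patterson \cite{KP} on a Levi subgroup of type $A_4\times A_3$. Its Fourier--Jacobi coefficient along the unipotent orbit $D_6$ is a function on $\Sp_4(\A)$, which we integrate against a cusp form in $\pi$.

\begin{theo}[see Theorems~\ref{theorem:unfolding} and \ref{theorem:unramified}]\label{theo:integral}
The integral is Eulerian, and represents
\[
L^S(s,\pi,r\otimes\chi)/d^S(s,\chi).
\]
Here $S$ is a sufficiently large finite set of places and $d^S(s,\chi)$ is the product of Hecke $L$-functions given by \eqref{eq:d}.
\end{theo}

The parabolic subgroup is the one used in \cite{GH} on the linear group. As in the symmetric square integral of Bump and Ginzburg \cite{BG1}, the exceptional representation enters through its semi-Whittaker model, which is unique. The point is that $d^S(s,\chi)$ has no factor $L^S(s,\chi)$. This leads to the following result.

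\begin{theo}[see Theorem~\ref{theorem:holomorphy} and Corollary~\ref{corollary:divisibility}]\label{theo:divisibility}
Let $\Pi$ be a self-dual cuspidal representation of $\GL_5(\A)$. For $S$ sufficiently large, $L^S(s,\Pi,\Sym^2)/\zeta_F^S(s)$ is holomorphic on $\Re(s)\geq1/2$, except possibly at real zeros of $\zeta_F$. For $F=\Q$ there is no exception.
\end{theo}

We do not treat the real zeros, which are not expected to exist. For a sufficiently ramified twist there are no exceptions over any $F$, and this is the case needed for our application.

Let $\pi_2$ be a unitary cuspidal representation of $\GL_2(\A)$. A non-tempered local component of $\pi_2$ is induced from $(\omega|\cdot|^{\vartheta},\omega|\cdot|^{-\vartheta})$, with $\omega$ unitary and $\vartheta>0$. The Ramanujan--Selberg conjecture says that there is no such component. Kim and Sarnak \cite[Appendix~2]{Kim} proved $\vartheta\leq7/64$ over $\Q$, and Blomer and Brumley \cite{BB} extended this to all number fields. As far as we know, this has remained the best exponent in that generality (for recent work on $\GL_m$ over $\Q$ see \cite{Ind}). It comes from applying the methods of Duke and Iwaniec \cite{DI} and Luo, Rudnick and Sarnak \cite{LRS} to the symmetric square $L$-function of $\Sym^4\pi_2$, which has degree $15$. Theorem~\ref{theo:integral} lets us work in degree $14$.

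\begin{theo}[see Theorem~\ref{theorem:Ramanujan}]\label{theo:Ramanujan}
At every place of every number field, $\vartheta\leq13/120$. In particular, the first positive Laplace eigenvalue of a congruence subgroup of $\SL_2(\Z)$ is at least
\[
\frac14-\Big(\frac{13}{120}\Big)^2=\frac{3431}{14400}>\frac{975}{4096}.
\]
\end{theo}

The main obstacle is the unramified computation, which involves a unipotent integral of dimension $100$. We do not evaluate it directly. Since the exceptional representation is small, only five orbits contribute to the local Fourier--Jacobi module. This bounds the denominator of the local integral and gives it a functional equation. A global argument then shows that the numerator is independent of $\pi$ at almost all places: otherwise, the zeros of the local factors would accumulate. Finally, we read off the numerator from one asymptotic coefficient, which reduces to the Gindikin--Karpelevich formula and a Jacquet integral on $D_6$.

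Section~\ref{section:preliminaries} contains the root data and the facts we need on exceptional representations. In \S~\ref{section:FJ} we study the $p$-adic Fourier--Jacobi module. The zeta integral is introduced and unfolded in \S~\ref{section:zeta}, and \S~\ref{section:unramified} contains the unramified computation. Theorems~\ref{theo:divisibility} and \ref{theo:Ramanujan} are proved in \S~\ref{section:applications}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Preliminaries}\label{section:preliminaries}
In this section $F$ is a number field or one of its completions, and $\psi$ is a nontrivial character of $F\backslash\A$ or of $F$. For a $p$-adic field we write $\mathcal{O}$, $\varpi$ and $q$ for the ring of integers, a uniformizer and the order of the residue field. A $p$-adic place is called \emph{good} if $p$ exceeds a suitable absolute constant and $\psi$ has conductor $\mathcal{O}$. Parabolic induction is normalized, and Jacquet modules are not.

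\subsection{The groups}\label{subsection:groups}
Let $Y$ be the lattice of vectors in $\Z^8\cup(\Z+\frac12)^8$ with even coordinate sum. Let $G$ be the split group of type $E_8$, with maximal torus $T$ and Weyl group $W$. We identify $Y$ with both the characters and the cocharacters of $T$. The roots are the $\alpha\in Y$ with $\ip{\alpha}{\alpha}=2$, and $N_\alpha$ is the root subgroup. For $y\in Y$, let $P_y=M_yU_y$ be the parabolic subgroup whose roots satisfy $\ip{y}{\alpha}\geq0$.

Let $D$ be the Levi subgroup of type $D_6$ with simple roots
\[
\alpha_i=e_i-e_{i+1}\quad(1\leq i\leq5),\qquad\alpha_6=e_5+e_6.
\]
The sum of its positive roots is $h=(10,8,6,4,2,0,0,0)$. We call $h(\alpha)=\ip{h}{\alpha}$ the weight of $\alpha$, and write $\g=\oplus\g_i$ for the corresponding grading. Put $L=M_h$, $V=U_h$ and $V_2=\exp\g_{\geq2}$. The roots of weight $0$ are $\pm e_i\pm e_j$ with $6\leq i<j\leq8$. Those of weight $2$ are $\alpha_1,\ldots,\alpha_4$ and $e_5\pm e_j$ with $6\leq j\leq8$. Those of weight $1$ are, for signs $\epsilon,\epsilon'$,
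\begin{align*}
\ra_{\epsilon\epsilon'}&=\tfrac12(-1,1,1,-1,1,\epsilon\epsilon',\epsilon,\epsilon'),\\
\rb_{\epsilon\epsilon'}&=\tfrac12(1,-1,-1,1,1,\epsilon\epsilon',\epsilon,\epsilon'),\\
\rc_{\epsilon\epsilon'}&=\tfrac12(1,-1,1,-1,-1,-\epsilon\epsilon',\epsilon,\epsilon').
\end{align*}
Let $\ff\in\g^*$ be the sum of the coordinates along $\alpha_1,\ldots,\alpha_6$ in a Chevalley basis, and put $\psi_V(v)=\psi(\ff(\log v))$. This is a character of $V_2$. The elements $h$ and $\ff$ belong to a principal $\mathfrak{sl}_2$-triple of $D$, so $\ff([x,x'])$ is a symplectic form on $\g_1$.

The stabilizer of $\ff$ in $L^{\mathrm{der}}=\mathrm{Spin}_6=\SL_4$ is $H=\mathrm{Spin}_5=\Sp_4$. Its maximal torus $T_H$ is generated by the images of the cocharacters
\[
\gamma_1=e_7+e_8,\qquad\gamma_2=e_7-e_8.
\]
For $\lambda\in\Z^2$ put $\varpi^\lambda=\gamma_1(\varpi^{\lambda_1})\gamma_2(\varpi^{\lambda_2})$. Let $B_H=T_HN_H$ be the Borel subgroup whose simple root subgroups are $N_{e_7-e_8}$ and a diagonal subgroup of $N_{e_8+e_6}N_{e_8-e_6}$. Then $\delta_{B_H}^{1/2}(\gamma_1(a_1)\gamma_2(a_2))=|a_1|^2|a_2|$. Let $Q=\GL_2\ltimes N_Q$ be the Siegel parabolic subgroup.

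Our parabolic subgroup of $G$ is $P=MU=P_\kappa$, where
\[
\kappa=(-3,-2,-2,-1,-1,0,1,0).
\]
The $32$ roots orthogonal to $\kappa$ form a system of type $A_4\times A_3$, with chains of simple roots
\begin{equation}\label{eq:chains}
(\alpha_4,\ \ra_{+-},\ e_8+e_6,\ \rb_{+-}),\qquad(e_8-e_6,\ \rc_{+-},\ \alpha_2).
\end{equation}
So $\kappa$ is conjugate to the fundamental weight of norm $20$. The numbers of roots with $\ip{\kappa}{\alpha}=1,\ldots,5$ are $40,30,20,10,4$, and no larger value occurs. In particular the roots of $U$ add up to $11\kappa$. Let $B_M=TN_M$ be the Borel subgroup of $M$ defined by \eqref{eq:chains}, and $\rho_M$ the half sum of its roots. Then
\begin{equation}\label{eq:mu}
\mu=\rho_M+\kappa/2=(-1,0,-1,0,-1,0,4,1),
\end{equation}
since this vector pairs to $1$ with the roots \eqref{eq:chains} and to $10$ with $\kappa$. The ends of the two chains are denoted by
\[
\beta_1=\alpha_4,\qquad\beta_2=\rb_{+-},\qquad\beta_3=e_8-e_6,\qquad\beta_4=\alpha_2.
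\]
Their values at $\gamma_1(a_1)\gamma_2(a_2)$ are $1$, $a_2$, $a_1/a_2$ and $1$.

All roots of weight $1$ or $2$ have $\ip{\kappa}{\alpha}\leq0$, hence so do all roots of $V$. Thus $V=V_MV^-$, where $V_M=V\cap M$ and $V^-=V\cap U_{-\kappa}$. We have $N_M=V_MN_{e_8+e_6}N_{e_8-e_6}$ and $H\cap P=Q$. Also $N_Q\subset U$, and the character $\kappa$ of $M$ restricts to the determinant on $\GL_2$.

\subsection{The cover and the Weil representation}\label{subsection:cover}
Let $\widetilde{G}$ be the double cover of Matsumoto \cite{Mat}, local or global. It splits canonically over unipotent subgroups, over $G(F)$ in the global case, and over $K=G(\mathcal{O})$ at good places. The commutator of $y(a)$ and $y'(b)$ in $\widetilde{T}$ is $(a,b)_2^{\ip{y}{y'}}$. The Steinberg lifts of the elements $\alpha(a^2)$ generate a central $W$-stable copy of the group $T^2$ of squares, and we always lift squares in this way. Since $Y$ is unimodular, over a local field there is a unique irreducible genuine representation $\tau$ of $\widetilde{T}$ which is trivial on $T^2$.

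The long roots of $H$ are roots of $G$, so $\widetilde{H}$ is the metaplectic cover of $\Sp_4$. As a symplectic $H$-module, $\g_1=F^4\otimes F^3$. Here $F^3$ has a basis indexed by $\ra,\rb,\rc$ and a nondegenerate symmetric form. Its Gram matrix has zero diagonal, because the sum of two roots of one family is never a root. Hence its other entries are nonzero, and \emph{the inverse matrix has nonzero diagonal entries}.

Let $\g_1^{\pm}$ be the Lagrangians spanned by the root spaces with $\epsilon=\pm$, and put $\cY=(\g_1^+)^*$. Write $y=(y_\ra,y_\rb,y_\rc)\in(F^2)^3$ for its elements. Let $\omega$ be the Weil representation of $\widetilde{H}\ltimes V$ on $\mathcal{S}(\cY)$, on which $V_2$ acts by $\psi_V^{-1}$. It is genuine. The group $\exp\g_1^-$ acts by translations, and
\begin{align*}
\omega(v)\Phi(y)&=\psi_y(v)^{-1}\Phi(y),&&v\in V_2\exp\g_1^+,\quad\psi_y(v)=\psi((\ff+y)(\log v)),\\
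\omega(m)\Phi(y)&=\mathsf{w}(m)|\det m|^{3/2}\Phi(ym),&&m\in\widetilde{\GL}_2,\quad ym=y\circ\Ad(m).
\end{align*}
Here $\mathsf{w}$ is a Weil factor, trivial on squares. The group $N_Q$ acts on $\Phi(y)$ by the character attached to the Gram matrix of $y$, computed with the inverse form on $F^3$.

Let $y_0$ be the coordinate along $\rb_{+-}$. Its stabilizer in $Q$ is $\gamma_1(F^*)N_H$. By the observation above, $N_Q$ acts on $\Phi(y_0)$ by a character which is nontrivial on $N_{e_7-e_8}$ and trivial on the other two root subgroups.

\subsection{Exceptional representations}\label{subsection:exceptional}
Let $M'\supset T$ be a Levi subgroup which is conjugate into $M$. Locally, its exceptional representation $\Theta_{M'}$ is the unique irreducible subrepresentation of the principal series induced from $\tau\delta_{B_{M'}}^{-1/4}$. Put $\Theta=\Theta_M$. Up to a central isogeny of degree $3$, $M$ is the Levi subgroup $\mathrm{S}(\GL_5\times\GL_4)$ of $\SL_9$, so these are the representations of \cite{KP}. For the case of Levi subgroups, and for constant terms, see \cite[\S~1]{BG1} and Frahm and Kaplan \cite[\S~4.3]{FK}. We use the following properties.
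\begin{enumerate}[label=(E\arabic*),leftmargin=*]
\item\label{E1} For a parabolic subgroup $M''U''$ of $M'$, $\Theta_{M'}$ maps onto $\delta_{M''U''}^{1/4}\Theta_{M''}$. At good places this is the whole Jacquet module along $U''$.
\item\label{E2} At good places $\Theta_{M'}$ has a spherical vector $\theta^0$. It is not generic if the roots of $M'$ contain $A_2$.
\item\label{E3} The global representation $\otimes_v\Theta_{M',v}$ is realized by residues of Borel Eisenstein series, and is square integrable modulo the center. Its constant term along $U''$ is given by the map in \ref{E1}.
\end{enumerate}
Let $\psi_M$ be the character of $N_M$ given by $\psi$ on each $N_{\beta_i}$, and trivial on the other simple root subgroups.

\begin{lemma}\label{lemma:semi-Whittaker}
Over any local field, $\Theta$ has an $(N_M,\psi_M)$-equivariant functional $\ell$ with the following properties.
\begin{enumerate}[leftmargin=*]
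\item For $\theta\in\Theta$ there is $\Psi_\theta\in\mathcal{S}(F^4)$, even in each variable, such that
\begin{equation}\label{eq:ell on squares}
\ell(\Theta(t^2)\theta)=\delta_{B_M}^{1/4}(t^2)\Psi_\theta(\beta_1(t),\ldots,\beta_4(t)),\qquad t\in T.
\end{equation}
Every such function arises from some $\theta$ for which $\ell(\Theta(t)\theta)=0$ unless all $\beta_i(t)$ are squares.
\item At good places $\ell$ is unique up to a scalar, and may be normalized so that $\Psi_{\theta^0}$ is the characteristic function of $\mathcal{O}^4$. For $t=y(\varpi)$ we then have $|\ell(\Theta(t)\theta^0)|\leq\delta_{B_M}^{1/4}(t)$, and $\ell(\Theta(t)\theta^0)=0$ unless all $\ip{y}{\beta_i}$ are even.
\item The global Fourier coefficient along $(N_M,\psi_M)$ is a nonzero multiple of $\otimes_v\ell_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \ref{E1} and \ref{E3} we may replace $M$ with the Levi subgroup whose roots are $\pm\beta_i$. The $\beta_i$ are pairwise orthogonal and form part of a basis of $Y$, so they span a Lagrangian in $Y/2Y$. Hence the restriction of $\tau$ to the torus of $\widetilde{\SL}{}_2^4$ is the sum of all genuine characters trivial on squares, each occurring once. The restriction of the exceptional representation to $\widetilde{\SL}{}_2^4$ is therefore
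\[
\bigoplus_{a\in(F^*/F^{*2})^4}\omega^+_{a_1}\otimes\cdots\otimes\omega^+_{a_4},
\]
where $\omega_a^+$ is the even Weil representation for $\psi(a\,\cdot)$. An element $t\in\widetilde{T}$ multiplies the index $a$ by $(\beta_i(t))_i$. Only the summand $a=1$ has a $\psi_M$-functional. It is unique, namely evaluation at $(1,1,1,1)$, and we take it for $\ell$.

Let $\Psi_\theta$ be the component of $\theta$ in this summand. The element $t^2$ is the product of an element of the torus of $\widetilde{\SL}{}_2^4$ and an element centralizing this group. So it acts on the summand by a multiple of the dilation by $(\beta_i(t))_i$. Evaluation at $0$ factors through the inducing representation, hence the multiple is $\delta_{B_M}^{1/4}(t^2)$. This proves (1).

At a good place, the summands with a spherical vector are those with unit $a_i$, and $T(\mathcal{O})$ permutes them transitively. So $\theta^0$ has a nonzero spherical component in each of them and in no other, which gives (2). For (3), a nonzero genuine automorphic form on $\widetilde{\SL}_2$ has a nonconstant Fourier coefficient, and $T(F)$ is transitive on generic characters.
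\end{proof}

\begin{lemma}\label{lemma:small}
At a good place, let $\mathfrak{m}'=\oplus\mathfrak{m}'_i$ be the grading defined by a cocharacter of $T$, and let $\phi\in(\mathfrak{m}'_2)^*$. Regard $\phi$ as a nilpotent element in a product of matrix algebras. Let $X$ be the space of coinvariants of $\Theta_{M'}$ under $\exp\mathfrak{m}'_{\geq2}$ and the character $\psi\circ\phi\circ\log$.
\begin{enumerate}[leftmargin=*]
\item If $\phi^2\neq0$, then $X=0$.
\item If $\phi^2=0$, $\phi$ has maximal rank among such elements and $\mathfrak{m}'_1=0$, then $\dim X<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the theorem of M{\oe}glin and Waldspurger \cite{MW1}, extended to covers in \cite{Pat}. It says that for a maximal orbit in the local character expansion, the associated degenerate Whittaker quotients are nonzero and finite-dimensional. In type $A$ every nilpotent element is regular in a Levi subalgebra. So by \ref{E1} and \ref{E2}, the maximal orbits have square zero.

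Suppose that $\theta$ has nonzero image in $X$ and is fixed by the congruence subgroup of level $j$. As in \cite{MW1}, average $\theta$ against the character over a large compact subgroup of $\exp\mathfrak{m}'_{\geq2}$, and translate by the cocharacter at $\varpi^n$. For large $n$ we get a nonzero vector on which the congruence subgroup of level $n+j$ acts by $\psi(\varpi^{-2n}\phi(\log k))$. Thus $\phi$ is congruent modulo $\varpi^{n-j}$ to an element of an orbit in the character expansion. Hence $\phi$ lies in the closure of a maximal orbit, and both assertions follow.
\end{proof}

In particular, on a factor $\SL_n$ of $M'$, if the first row acts on a quotient of $\Theta_{M'}$ through a nontrivial character of the entry $(1,2)$, then the second row acts trivially. The same holds for the last two columns. We call this the \emph{two rows rule}. Since it can be tested at one place, it also holds for global Fourier coefficients.

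\subsection{The induced representation}\label{subsection:induced}
Let $\xi$ be a unitary character of $F^*$, or of $F^*\backslash\A^*$, and put $\chi=\xi^2$. Define
\[
I(s)=\Ind_{\widetilde{P}}^{\widetilde{G}}\big(\Theta\otimes(\xi|\cdot|^{s/2-1/4})\circ\kappa\big).
\]
We may also realize $I(s)$ by induction from $P_{\kappa'}$, for any $\kappa'\in W\kappa$.

Let $\eta$ be a cocharacter of $T_H$ and let $b$ be a square. We will need the product of four positive factors attached to $\eta(b)$. They are $\delta_{P_{\kappa'}}^{1/2}|\kappa'|^{s/2-1/4}$; the Jacobian on $(V\cap P_{\kappa'})\backslash V$; the eigenvalue on the Jacquet module of $\Theta_{M_{\kappa'}}$ along $M_{\kappa'}\cap U_\eta$; and the eigenvalue on the coinvariants of $\omega$ under the $\eta$-positive part of $\g_1$. The roots of $U_{\kappa'}$ add up to $11\kappa'$, so this product is $|b|^{e(\kappa',\eta)}$, where
\[
e(\kappa',\eta)=\Big(\frac s2-\frac{23}4\Big)\ip{\kappa'}{\eta}+\sum_{\substack{h(\alpha)\geq0\\ \ip{\kappa'}{\alpha}>0}}\ip{\alpha}{\eta}+\frac14\sum_{\substack{\ip{\kappa'}{\alpha}=0\\ \ip{\alpha}{\eta}>0}}\ip{\alpha}{\eta}+\frac12\sum_{\substack{h(\alpha)=1\\ \ip{\alpha}{\eta}>0}}\ip{\alpha}{\eta}.
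\]
For $\kappa'=\kappa$ the first sum runs over $e_7\pm e_6$ and $e_7\pm e_8$. The three sums are $4,9,3$ for $\eta=\gamma_1$, and $8,14,6$ for $\eta=\gamma_1+\gamma_2$. Hence
\begin{equation}\label{eq:e main}
e(\kappa,\gamma_1)=s/2+2,\qquad e(\kappa,\gamma_1+\gamma_2)=s+3.
\end{equation}

Now let $F$ be local. For $f\in I(s)$ and $\Phi\in\mathcal{S}(\cY)$, put
\begin{equation}\label{eq:seed}
\cF_{f,\Phi}(g)=\int_{V^-}\ell(f(vg))\,\omega(vg)\Phi(y_0)\,dv,\qquad g\in H.
\end{equation}
By Lemma~\ref{lemma:semi-Whittaker}, $|\ell(\Theta(tk)\theta)|\ll\delta_{B_M}^{1/4}(t)$ for $t\in T$ and $k$ in a compact set. So \eqref{eq:seed} is dominated by a Gindikin--Karpelevich integral on $G$, and converges absolutely for $\Re(s)\gg0$. On the left it transforms under $N_H$ by a character, which we call $\psi_H^{-1}$. This character is generic: $\ell$ accounts for the short simple root, and $\omega$ for the long one. For $t=\gamma_1(a_1)\gamma_2(a_2)$, \eqref{eq:e main} gives
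\begin{equation}\label{eq:seed on torus}
\cF_{f,\Phi}(t)=\delta_{B_H}^{1/2}(t)\,\xi(a_1a_2)|a_1a_2|^{s/2}\int_{V^-}\mathsf{w}(t)\delta_{B_M}^{-1/4}(t)\,\ell(\Theta(t)f(v))\,\omega(v)\Phi(a_2y_0)\,dv.
\end{equation}

\section{The $p$-adic Fourier--Jacobi module}\label{section:FJ}
In this section $F$ is the completion at a good place and $\xi$ is unramified. Put
\[
u=\xi(\varpi)q^{-s/2},\qquad X=u^2=\chi(\varpi)q^{-s}.
\]
We treat $u$ as an indeterminate, so that $I(s)$ is a representation over $\C[u^{\pm1}]$. Let $J=(I(s)\otimes\omega)_V$. It is a smooth representation of $H$.

Let $K_H=H(\mathcal{O})$. Identify the spherical Hecke algebra $\cH$ of $H$ with the Laurent polynomials in $t=(t_1,t_2)$ which are invariant under the Weyl group $W_H$. Let $\chi_\lambda$ be the character of $\SO_5(\C)$ of highest weight $\lambda$. Put $\cG=\ind_{N_H}^H\psi_H^{-1}$, with scalars $\C[u^{\pm1}]$. By the Casselman--Shalika formula \cite{CS}, the map
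\begin{equation}\label{eq:CS}
\cF\mapsto\sum_{\lambda_1\geq\lambda_2\geq0}\delta_{B_H}^{-1/2}(\varpi^\lambda)\cF(\varpi^\lambda)\chi_\lambda(t)
\end{equation}
is an isomorphism $\cG^{K_H}\to\cH[u^{\pm1}]$ of $\cH[u^{\pm1}]$-modules. Define six irreducible elements of $\cH[u^{\pm1}]$ by
\[
\cP_0^{\pm}=\prod_{x}(1\mp xu),\qquad\cP_1^{\pm}=\prod_{x'}(1\mp x'u^2),\qquad\cP_2^{\pm}=\prod_{x}(1\mp xu^2),
\]
where $x$ runs over $t_1^{\pm1},t_2^{\pm1}$ and $x'$ over the four monomials $t_1^{\pm1}t_2^{\pm1}$. Let $\cP_{\max}$ be the product of all six.

\begin{proposition}\label{proposition:filtration}
The module $J$ contains a copy of $\cG$, on which the map $f\otimes\Phi\mapsto\cF_{f,\Phi}$ is the identity. The module $(J/\cG)^{K_H}$ is annihilated by $\cP_{\max}\,\mathfrak{a}$, where $\mathfrak{a}$ is an ideal of $\cH[u^{\pm1}]$. The zero set of $\mathfrak{a}$ is a finite union of curves $t=t(u)$, with $t(u)$ nonconstant.
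\end{proposition}
\begin{proof}
Every flag in a symplectic space has an adapted symplectic basis. Together with the Bruhat decomposition, this shows that each $HV$-orbit on $P\backslash G$ contains a point $P_{\kappa'}$, with $\kappa'\in W\kappa$. So $J$ has a finite filtration whose quotients are compactly induced from $H\cap P_{\kappa'}$, with fibers
\[
E_{\kappa'}=(\Theta_{M_{\kappa'}}\otimes\omega)_{V\cap P_{\kappa'}}.
\]
The map to the induced representation is the integral of $f(vg)\otimes\omega(vg)\Phi$ over $(V\cap P_{\kappa'})\backslash V$.

\begin{claim}\label{claim:five}
If $E_{\kappa'}\neq0$, then up to $W_H$ the vector $\kappa'$ is $\kappa$ or one of the following.
\[
\begin{array}{l|l}
\kappa_2=(-3,-2,-2,-1,0,0,1,1)&(\rb_{-+},\ e_7-e_8,\ \ra_{-+}),\quad(\alpha_2,\ \rc_{++},\ \alpha_6)\\
\kappa_3=(-3,-2,-1,-1,0,0,2,1)&(\rb_{+-},\ \ra_{-+},\ \rc_{+-}),\quad(\alpha_6)\\
\kappa_4=(-2,-2,-1,-1,0,0,3,1)&(\alpha_1),\quad(\alpha_3),\quad(\alpha_5),\quad(\alpha_6)\\
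\kappa_5=\frac12(-5,-5,-3,-3,-1,1,3,1)&(\ra_{+-},\ \rc_{-+},\ \rb_{+-}),\quad(\alpha_6,\ e_8-e_6)
\end{array}
\]
The right column lists the chains of simple roots of the Levi subgroup $M_i\subset M_{\kappa_i}$ generated by the roots of weight $0$, $\pm1$ and $\pm2$.
\end{claim}
\begin{claim}\label{claim:finite}
For $i=3,4,5$, the space $E_{\kappa_i}$ is finite-dimensional.
\end{claim}

We postpone the proofs. For $i=3,4,5$ we have $H\cap P_{\kappa_i}=B_H$. The torus acts on the constituents of $E_{\kappa_i}$ by fixed characters multiplied by $\varpi^\lambda\mapsto u^{\ip{\kappa_i}{\lambda_1\gamma_1+\lambda_2\gamma_2}}$. So these three orbits are annihilated by an ideal $\mathfrak{a}$ of the stated type.

For the other pieces we use a remark. Suppose that a module is parabolically induced, from the parabolic subgroup of $H$ defined by $\eta$, and that $\eta(\varpi^2)$ acts on the inducing representation by a scalar $c$. Then its $K_H$-fixed vectors are annihilated by $\prod(1-ct^{2\eta'})$, where $\eta'$ runs over $W_H\eta$. This follows from the definition of the Satake transform.

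Consider $\kappa_2$. Here $H\cap P_{\kappa_2}$ is the parabolic subgroup defined by $\gamma_1$. There are eight roots of $M_{\kappa_2}$ with $\ip{\alpha}{\gamma_1}>0$. They are $e_4+e_7$, $e_4+e_8$, and the six half-integral roots which end with the signs $(+,+)$ and begin with $(+,-,+,-)$, $(+,+,-,-)$ or $(-,+,+,+)$. All of them except $\rc_{++}$ have weight at least $3$. By the two rows rule, $N_{\rc_{++}}$ also acts trivially on the $(V_2\cap M_{\kappa_2},\psi_V)$-coinvariants of $\Theta_{M_{\kappa_2}}$. The roots $\ra_{++}$ and $\rb_{++}$ lie in $U_{\kappa_2}$. Hence $E_{\kappa_2}$ is a quotient of the tensor product of the two modules in the definition of $e(\kappa_2,\gamma_1)$. In particular $H\cap U_{\gamma_1}$ acts trivially on it. The first sum in $e(\kappa_2,\gamma_1)$ runs over
\[
e_7\pm e_6,\quad e_8\pm e_6,\quad e_7+e_8,\quad e_5+e_7,\quad e_5+e_8,\quad\ra_{++},\quad\rb_{++}.
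\]
The three sums are $10,8,3$, so $e(\kappa_2,\gamma_1)=s+2$. After removing $\delta_{B_H}^{1/2}$, the element $\gamma_1(\varpi^2)$ acts by $u^4$. This orbit is annihilated by $\cP_2^+\cP_2^-$.

It remains to consider $\kappa$. The open cell $P\backslash PLV$ consists of two orbits, corresponding to the nondegenerate and the Lagrangian planes in $F^4$. The open one contains $(-3,-2,-2,-1,-1,1,0,0)$ and contributes nothing. So the contribution of $\kappa$ is a submodule of $J$, namely the image of the sections supported in the open cell. The $Q$-module $E_\kappa$ is the space of compactly supported sections of a sheaf on $\cY$, with stalks $\Theta_{V_M,\psi_y}$. The character $\psi_y$ is nontrivial on $N_{\alpha_4}$ and $N_{\alpha_2}$. By \eqref{eq:chains} and the two rows rule, the stalk vanishes unless $y_\ra=y_\rc=0$.

The stalk at $0$ is a quotient of the Jacquet module along $M\cap U_{\gamma_1+\gamma_2}$, and $N_Q$ acts trivially on it. By \eqref{eq:e main}, its contribution is annihilated by $\cP_1^+\cP_1^-$.

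The remaining points of the support form the orbit of $y_0$, with stabilizer $\gamma_1(F^*)N_H$. By the two rows rule, $N_{e_8+e_6}$ acts trivially on $\Theta_{V_M,\psi_{y_0}}$. Regard this stalk as a representation of the affine group $\gamma_1(F^*)N_{\beta_3}$. It has a submodule compactly induced from $\Theta_{N_M,\psi_M}$, which is one-dimensional by Lemma~\ref{lemma:semi-Whittaker}. This submodule contributes $\cG$, through the map \eqref{eq:seed}. The quotient is the space of $N_{\beta_3}$-coinvariants. It factors through the Jacquet module along $M\cap U_{\gamma_1}$, and $H\cap U_{\gamma_1}$ acts trivially on it. By \eqref{eq:e main}, its contribution is annihilated by $\cP_0^+\cP_0^-$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:five}]
If $\ip{\kappa'}{\alpha_i}>0$, then $N_{\alpha_i}$ acts trivially on $\Theta_{M_{\kappa'}}$ and by $\psi^{-1}$ on $\omega$, so $E_{\kappa'}=0$. If two adjacent $\alpha_i$ are orthogonal to $\kappa'$, then $E_{\kappa'}=0$ by Lemma~\ref{lemma:small}. Denote the first six coordinates of $-\kappa'$ by $a_1,\ldots,a_6$. We obtain
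\[
a_1\geq\cdots\geq a_5\geq|a_6|,\qquad a_1>a_3>a_5,\qquad a_2>a_4>|a_6|.
\]
Also $a_1+a_2\leq5$, because $e_1+e_2$ is a root. So $(a_2,a_4,|a_6|)$ is $(2,1,0)$ or $\frac12(5,3,1)$. In the first case $(a_1,a_3,a_5)$ is $(3,2,1)$, $(3,2,0)$, $(3,1,0)$ or $(2,1,0)$. In the second case it is $\frac12(5,3,1)$. Using $W_H$, make the last two coordinates nonnegative and nonincreasing. They are then determined by $\ip{\kappa'}{\kappa'}=20$, and the sign of $a_6$ is determined by $\kappa'\in Y$. The right column is read off from the list of roots in \S~\ref{subsection:groups}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:finite}]
Let $\Theta'$ be the space of $(V_2\cap M_{\kappa_i},\psi_V)$-coinvariants of $\Theta_{M_{\kappa_i}}$. The positive roots of $M_{\kappa_i}$ outside $M_i$ have weight at least $3$. So by \ref{E1} we may compute $\Theta'$ in $M_i$. For $i=4$ it is finite-dimensional by Lemma~\ref{lemma:small}.

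For $i=3,5$, the three simple roots of the factor $\SL_4$ have weight $1$, and $\psi_V$ is nontrivial on its entries $(1,3)$ and $(2,4)$. The entries $(1,2)$ and $(2,3)$ generate a Heisenberg group, which acts on $\Theta'$ with a nontrivial central character. The multiplicity of its irreducible representation is the dimension of the coinvariants of $\Theta'$ under the entry $(2,3)$. On $\SL_4$ these are the coinvariants under the Shalika unipotent subgroup and character (cf.\ \cite[\S~4.2]{FK}). They are finite-dimensional by Lemma~\ref{lemma:small}, applied with the weights $(0,2,0)$ on this factor.

In all three cases $\Theta'$ has finite length under $V\cap P_{\kappa_i}$. This group contains $\exp\g_1^+$, so its image in $\g_1$ is coisotropic. By the Stone--von Neumann theorem, each irreducible constituent of $\Theta'$ contributes at most one dimension to $E_{\kappa_i}$.
\end{proof}

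Let $f^0$ and $\Phi^0$ be the normalized spherical vectors. For small $u$ and $|t_1|=|t_2|=1$, let $R(t,u)$ be the sum \eqref{eq:CS} for $\cF=\cF_{f^0,\Phi^0}$. In \eqref{eq:seed on torus}, $f^0(v)$ involves a nonnegative power of $u$, and the power is positive unless $v\in K$. So $R(t,u)$ is a convergent power series in $u$, with constant term $1$.

\begin{corollary}\label{corollary:local FE}
We have $R=\cN/\cP$, where $\cP$ is a product of distinct elements among the $\cP_i^{\pm}$, $\cN\in\cH[u]$ and $\cN(t,0)=1$. Moreover,
\begin{equation}\label{eq:local FE}
\cN(t,q^{-1/2}u^{-1})/\cN(t,u)\quad\text{is independent of }t.
\end{equation}
\end{corollary}
\begin{proof}
Since $(J/\cG)^{K_H}$ is a torsion module, \eqref{eq:CS} extends uniquely to a linear map from $J^{K_H}$ to the field of fractions of $\cH[u^{\pm1}]$. It sends $f^0\otimes\Phi^0$ to $R$. The zero set of $\mathfrak{a}$ has codimension $2$, so the image lies in $\cP_{\max}^{-1}\cH[u^{\pm1}]$. Over $\C(u)$ the image is a fractional ideal of $\C(u)\otimes\cH$ containing $1$. Let $\cP$ be its least common denominator and put $\cN=\cP R$. By Gauss's lemma $\cN\in\cH[u^{\pm1}]$, and the power series expansion gives the first assertion.

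The standard intertwining operator $I(s)\to I(1-s)$, with $\xi$ replaced by $\xi^{-1}$ on the right, is an isomorphism over $\C(u)$. It preserves the line of spherical vectors. Since $J^{K_H}$ has rank one, it carries the fractional ideal for $u$ to the one for $u^*=q^{-1/2}u^{-1}$, by multiplication by $R(t,u^*)/R(t,u)$. Comparing the smallest principal fractional ideals containing them, we see that $\cN(t,u^*)/\cN(t,u)$ is a unit of the polynomial ring $\C(u)\otimes\cH$. So it belongs to $\C(u)$.
\end{proof}

\section{The zeta integral}\label{section:zeta}
\subsection{Local theory}
Let $F$ be a local field and let $\pi$ be an irreducible $\psi_H$-generic representation of $H$. For a Whittaker function $\mathcal{W}$ of $\pi$, put
\[
Z(\mathcal{W},f,\Phi,s)=\int_{N_H\backslash H}\mathcal{W}(g)\cF_{f,\Phi}(g)\,dg.
\]
By \eqref{eq:seed on torus} and the standard bounds for Whittaker functions, this converges absolutely for $\Re(s)\gg0$. For unramified data at a good place it equals $R(t,u)$, where $t$ is the Satake parameter of $\pi$.

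Over an Archimedean field we work with smooth vectors, and $Z$ is continuous. In this case ``data'' means an element of the completed tensor product of $\pi$, $I(s)$ and $\omega$, depending holomorphically on $s$.

\begin{lemma}\label{lemma:local data}
Let $\mathcal{W}$ be a Whittaker function of $\pi$, let $\Psi\in\mathcal{S}(F)$ be even and let $s_1\in\C$. There are data for which the local integral equals
\begin{equation}\label{eq:Tate}
a(s)\int_{F^*}\mathcal{W}(\gamma_1(b^2))\Psi(b)\chi(b)|b|^{s-4}\,d^*b,
\end{equation}
where $a(s)$ is entire and $a(s_1)\neq0$. In particular, there are data for which the local integral is entire and nonzero at $s_1$. Over a $p$-adic field it can be made identically $1$.
\end{lemma}
\begin{proof}
Use sections supported in $\widetilde{P}U_{-\kappa}$, whose restriction to $U_{-\kappa}$ has compact support and is independent of $s$. The data are then a smooth compactly supported function $\Xi$ on $U_{-\kappa}$, with values in $\pi\widehat\otimes\Theta\widehat\otimes\omega$. Write $g=m\bar n$, with $m\in\GL_2$ and $\bar n$ in the radical $N_Q^-$ opposite to $N_Q$. The integral becomes
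\[
\int_{N_Q^-}\int_{V^-}Z'\big((\pi(\bar n)\otimes1\otimes\omega(v\bar n))\,\Xi(v\bar n),s\big)\,dv\,d\bar n,
\]
where, for some constant $c$,
\[
Z'(\mathcal{W}\otimes\theta\otimes\Phi,s)=\int_{(N_H\cap\GL_2)\backslash\GL_2}\mathcal{W}(m)\,\ell(\Theta(m)\theta)\,\omega(m)\Phi(y_0)\,\xi(\det m)|\det m|^{s/2+c}\,dm.
\]
The set $V^-N_Q^-$ is a closed submanifold of $U_{-\kappa}$. So we can choose $\Xi$ on it to undo the operator $\pi(\bar n)\otimes1\otimes\omega(v\bar n)$, and obtain $Z'(\Xi',s)$ for any vector $\Xi'$.

Repeat this with $\Xi'$ regarded as a function on $\cY$, supported near $y_0$. Write $m=\gamma_1(b')m'$, where $m'$ lies in the group generated by $\gamma_2(F^*)$ and the negative root subgroup of $\GL_2$. The map $m'\mapsto y_0m'$ is an embedding. Choosing $\Xi'(y_0m')$ to undo the action of $m'$, and using \eqref{eq:seed on torus}, we obtain
\[
a(s)\int_{F^*}\mathcal{W}(t)\,\mathsf{w}(t)\delta_{B_M}^{-1/4}(t)\,\ell(\Theta(t)\theta)\,\xi(b')|b'|^{s/2-2}\,d^*b',\qquad t=\gamma_1(b').
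\]
Here $a(s)$ is the integral of $|\det m'|^{s/2}$ against a test function of our choice. By Lemma~\ref{lemma:semi-Whittaker} we can choose $\theta$ such that the integrand is supported on the squares $b'=b^2$, and $\Psi_\theta(1,1,b,1)=\Psi(b)$. This gives \eqref{eq:Tate}. For the last two assertions, take $\mathcal{W}(1)\neq0$ and $\Psi$ concentrated near $\pm1$.
\end{proof}

\subsection{Global theory}
Let $F$ be a number field. For a holomorphic section $f$ of $I(s)$, let $E(g;f,s)$ be the Eisenstein series. By \ref{E3} it is an iterated residue of a Borel Eisenstein series on $\widetilde{G}(\A)$, so it has a meromorphic continuation \cite{MW2}. The continuation extends continuously to smooth sections. This is the theorem of Lapid \cite{Lap}, whose proof rests on the Maass--Selberg relations and applies equally to covers; see also \cite{Wal}.

\begin{proposition}\label{proposition:Eisenstein}
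Let $\Re(s_0)\geq1/2$ and assume $(\chi|\cdot|^{i\Im(s_0)})^{2520}\neq1$. Then $E(g;f,s)$ is holomorphic at $s_0$, for every $f$.
\end{proposition}
\begin{proof}
By density we may assume that $f$ is $K$-finite. If $\Re(s_0)=1/2$ the assertion holds because $\Theta$ is square integrable \cite[VI.2.1]{MW2}. Otherwise, after twisting $\xi$ we may assume that $z=s_0-1/2$ is real and positive. We argue with leading exponents, in the spirit of \cite{BL}.

Use the Borel subgroup $B_MU$. The constant term of $E$ along its unipotent radical is a sum over the $w\in W$ which keep the roots of $N_M$ positive. At $s_0$, the element $y(a^2)$ acts on the term indexed by $w$, after normalization, through
\[
\chi(a)^{\ip{w\kappa}{y}}|a|^{\ip{x_w}{y}},\qquad x_w=w(z\kappa-\rho_M).
\]
The pairings of $w\kappa-w'\kappa$ with roots have absolute value at most $10$, and $2520=\mathrm{lcm}(1,\ldots,10)$. So these characters are distinct. Suppose there is a pole, and let $\phi$ be its leading coefficient. It is a nonzero automorphic form with cuspidal support on $T$. Since the term $w=1$ is entire, the exponents of $\phi$ are among the $x_w$ with $w\neq1$.

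For $x\in\R^8$, let $x^+$ be the nearest point in the closed dominant chamber. Then $x^+-x$ is a nonnegative combination of simple roots orthogonal to $x^+$. Among the exponents $x$ of $\phi$ with $\|x^+\|$ maximal, choose one for which the support $\Delta$ of this combination is minimal. Put $\nu=x^+$, and let $M'$ be the standard Levi subgroup attached to $\Delta$. If $x'$ is an exponent with $x'-\nu$ in the span of $\Delta$, then $\ip{x'}{\nu}=\|\nu\|^2$. Maximality gives $x'^+=\nu$, and minimality shows that $\nu-x'$ is a strictly positive combination of $\Delta$. By Langlands' criterion \cite[I.4.11]{MW2}, the corresponding part of the constant term of $\phi$ on $\widetilde{M}'(\A)$ is square integrable modulo the center, after untwisting by $\nu$.

Choose a good place $v$ where $\phi$ is spherical and $\chi_v(\varpi)^{2520}\neq1$. The local component at $v$ of an irreducible constituent is unitary. So its Satake parameter is conjugate to that of its Hermitian dual. Thus for one of these exponents $x_w$, some element of $W_{M'}$ fixes $w\kappa$ and negates $x_w-\nu$. Hence
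\[
\ip{\nu}{w\kappa}=\ip{x_w}{w\kappa}=z\|\kappa\|^2,\qquad
\|\nu\|^2=\ip{\nu}{x_w}=z^2\|\kappa\|^2-\ip{\nu}{w\rho_M}\leq z^2\|\kappa\|^2.
\]
By the Cauchy--Schwarz inequality, $\nu=z\,w\kappa$. So $w\kappa$ is dominant and $w=1$, a contradiction.
\end{proof}

Let $\pi$ be a globally generic cuspidal representation of $H(\A)$. After conjugation by $\mathrm{GSp}_4(F)$, which does not change its partial $L$-functions, we may assume that it is $\psi_H$-generic. Let $\mathcal{T}_\Phi(g)=\sum_{y\in\cY(F)}\omega(g)\Phi(y)$ be the theta series. For $\varphi\in\pi$, define
\[
Z(\varphi,f,\Phi,s)=\int_{H(F)\backslash H(\A)}\int_{V(F)\backslash V(\A)}\varphi(g)\,\mathcal{T}_\Phi(vg)\,E(vg;f,s)\,dv\,dg.
\]
The product of the two genuine functions descends to $H(\A)$. Since $\varphi$ decays rapidly, $Z$ is holomorphic wherever $E$ is.

\begin{theorem}\label{theorem:unfolding}
For factorizable data and $\Re(s)\gg0$, with suitable measures,
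\[
Z(\varphi,f,\Phi,s)=\prod_vZ(\mathcal{W}_v,f_v,\Phi_v,s),
\]
where $\prod_v\mathcal{W}_v$ is the $\psi_H$-Whittaker coefficient of $\varphi$. The product converges even when the local integrands are replaced by their absolute values.
\end{theorem}
\begin{proof}
The convergence follows from \eqref{eq:seed on torus} and the bound after \eqref{eq:seed}, by comparison with the global Gindikin--Karpelevich integral. It also justifies the manipulations below.

Split the sum defining $E$ according to the orbits of $H(F)V(F)$. Fix a good place $v$ where $\pi$ and $\xi$ are unramified, and fix the data at all other places. The contribution of the orbits outside the open cell is an $H$-invariant form on $\pi_v\otimes J_v$. It vanishes on $\pi_v\otimes\cG$. By Proposition~\ref{proposition:filtration} it is zero for all but finitely many values of $u$, hence identically. The open orbit contributes zero by Lemma~\ref{lemma:small}. What remains is
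\[
\int_{Q(F)\backslash H(\A)}\varphi(g)\int_{V^-(\A)}\sum_{y\in\cY(F)}f(vg)^{V_M,\psi_y}\,\omega(vg)\Phi(y)\,dv\,dg,
\]
where $f(vg)^{V_M,\psi_y}$ is a Fourier coefficient of the automorphic form $f(vg)\in\Theta$.

By the two rows rule, only $y$ with $y_\ra=y_\rc=0$ contribute. The term $y=0$ is invariant under $N_Q(\A)$, so it vanishes by cuspidality. The other terms collapse to $y=y_0$, with $Q(F)$ replaced by $\gamma_1(F^*)N_H(F)$. Now expand along $N_{e_8+e_6}N_{e_8-e_6}$. On the first factor only the trivial character occurs, again by the two rows rule. The constant term along the second factor gives a function invariant under $(H\cap U_{\gamma_1})(\A)$, which is removed by cuspidality. The group $\gamma_1(F^*)$ permutes the remaining characters simply transitively. We arrive at
\[
\int_{N_H(F)\backslash H(\A)}\varphi(g)\int_{V^-(\A)}f(vg)^{N_M,\psi_M}\,\omega(vg)\Phi(y_0)\,dv\,dg.
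\]
Integrate over $N_H(F)\backslash N_H(\A)$ and apply Lemma~\ref{lemma:semi-Whittaker}~(3).
\end{proof}

\section{The unramified computation}\label{section:unramified}
At a good place, with $X=\chi(\varpi)q^{-s}$ as before, abbreviate $[k,j]=1-q^{-j}X^k$. Thus $[k,j]^{-1}=L(ks+j,\chi^k)$. Define $d(s,\chi)$ by
\begin{equation}\label{eq:d}
\begin{split}
d(s,\chi)^{-1}={}&[1,1][1,2]^2[1,3]^2[1,4][1,5]\cdot[2,0][2,1][2,2]^2[2,3][2,4]\\
&\cdot[3,0][3,1][3,2][3,3]\cdot[4,0][4,2]\cdot[5,0].
\end{split}
\end{equation}
The weights of $r$ are $t_i^{\pm2}$, $t_1^{\pm1}t_2^{\pm1}$, $t_i^{\pm1}$, and $1$ with multiplicity two. So
\begin{equation}\label{eq:L factor}
L(s,\pi,r\otimes\chi)^{-1}=(1-X)^2\,\cP_0^+\cP_0^-\cP_1^+\cP_2^+.
\end{equation}

\begin{theorem}\label{theorem:unramified}
There is a finite set of places $S_0$, depending only on $F$ and $\psi$, such that for $v\notin S_0$ and all unramified $\pi_v$ and $\xi_v$,
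\[
R(t,u)=\frac{L(s,\pi_v,r\otimes\chi_v)}{d(s,\chi_v)}.
\]
\end{theorem}
\begin{proof}
Write $R=\cN/\cP$ as in Corollary~\ref{corollary:local FE}. The proof rests on three claims.

\begin{claim}\label{claim:independent}
For almost all $v$, the polynomial $\cN=\cN(u)$ is independent of $t$.
\end{claim}

Fix such a place and a small $u\neq0$. Put
\[
b_\lambda=u^{-\lambda_1-\lambda_2}\delta_{B_H}^{-1/2}(\varpi^\lambda)\cF_{f^0,\Phi^0}(\varpi^\lambda).
\]
This is the integral in \eqref{eq:seed on torus}, and its integrand is dominated uniformly in $\lambda$. Let $\lambda$ stay in a class $p\in(\Z/2)^2$, and let first $\lambda_1\to\infty$ and then $\lambda_2\to\infty$. By \eqref{eq:ell on squares}, the functionals $\mathsf{w}(\varpi^\lambda)\delta_{B_M}^{-1/4}(\varpi^\lambda)\,\ell\circ\Theta(\varpi^\lambda)$ converge pointwise at each step. Call the final limit $\ell_p$. By dominated convergence the $b_\lambda$ also converge at each step, with final limit
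\[
b_{p}^\infty=\int_{V^-}\ell_p(f^0(v))\,\omega(v)\Phi^0(0)\,dv.
\]
The functional $\ell_p$ transforms under $N_M$ by a character which is nontrivial only on $N_{\alpha_2}$ and $N_{\alpha_4}$. So by \ref{E1} it is a Whittaker functional on $\Theta_{M_0}$, where $M_0=M\cap D$ has the roots $\pm\alpha_2,\pm\alpha_4$. By Lemma~\ref{lemma:semi-Whittaker}, $\ell_0(\theta^0)=1$ and $\ell_p(\theta^0)=0$ for $p\neq0$.

By \eqref{eq:mu}, $I(s)$ embeds in the principal series, for the Borel subgroup $B_MU$, whose inducing representation takes $\alpha(\varpi^2)$ to
\begin{equation}\label{eq:x alpha}
\mathbf{x}(\alpha)=X^{\ip{\kappa}{\alpha}}q^{\ip{\mu}{\alpha}}.
\end{equation}
Let $f_D$ be the normalized spherical vector in the representation of $\widetilde{D}$ induced, through $P\cap D$, from the twist of $\Theta_{M_0}$ with this parameter. Put $V_0=V^-\cap D$. For a Whittaker functional $\ell'$ on $\Theta_{M_0}$, define
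\[
\cD(\ell')=\int_{V_0}\ell'(f_D(v))\psi_V^{-1}(v)\,dv.
\]

\begin{claim}\label{claim:GK}
We have $b^\infty_p=\Gamma\cdot\cD(\ell_p)$, where
\[
\Gamma=\frac{[1,2][1,3]^2[1,4][1,5]}{[1,0]^2[1,1]^3}\cdot\frac{[2,2]^2[2,3][2,4]}{[2,0]^2[2,1]^2}\cdot\frac{[3,2][3,3]}{[3,0]^2}\cdot\frac{[4,2]}{[4,0]}.
\]
\end{claim}

\begin{claim}\label{claim:D6}
The integral $\cD(\ell')$ is a polynomial in $u$ of degree at most $64$. It is divisible by
\[
\Omega=[1,1]^4[1,2][2,1]^3[3,0][3,1][4,0][5,0],
\]
which has degree $52$. Furthermore, $\cD(\ell')=\ell'(\theta^0)+O(u^2)$ and $\cD(\ell_0)=\Omega+O(u^3)$.
\end{claim}

We finish the proof of the theorem before proving the claims. For signs $\epsilon_1,\epsilon_2$, put $\epsilon=\epsilon_1\epsilon_2$ and
\[
C(\epsilon_1,\epsilon_2)=\sum_p\epsilon_1^{p_1}\epsilon_2^{p_2}\,b_p^\infty.
\]
By Claims~\ref{claim:GK} and \ref{claim:D6},
\begin{equation}\label{eq:C}
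C(\epsilon_1,\epsilon_2)=\Gamma\,\Omega\,\cD_{\epsilon_1,\epsilon_2}(u),\qquad\deg\cD_{\epsilon_1,\epsilon_2}\leq12,\qquad\cD_{\epsilon_1,\epsilon_2}=1+O(u^2),
\end{equation}
and the average of the four polynomials $\cD_{\epsilon_1,\epsilon_2}$ is $1+O(u^3)$. In particular $C(\epsilon_1,\epsilon_2)\neq0$.

Let $\Delta(t)=(1-t_1^{-1}t_2)(1-t_1^{-1}t_2^{-1})(1-t_1^{-1})(1-t_2^{-1})$. By the Weyl character formula, $\Delta R$ is the sum of $\sum_\lambda b_\lambda(t_1u)^{\lambda_1}(t_2u)^{\lambda_2}$ and seven of its Weyl translates, multiplied by monomials. Let $t_1\to\epsilon_1/u$ radially, with $|u|<|t_2|<|u|^{-1}$. Only the two series in which $\lambda_1$ is the exponent of $t_1$ can be unbounded. When next $t_2\to\epsilon_2/u$, only the first of these two can be unbounded. By Abel's theorem,
\begin{equation}\label{eq:Abel}
C(\epsilon_1,\epsilon_2)=\lim_{t_2\to\epsilon_2/u}(1-t_2^2X)\lim_{t_1\to\epsilon_1/u}(1-t_1^2X)\,\frac{\Delta(t)\,\cN(u)}{\cP(t,u)}.
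\end{equation}

We first determine $\cP$. The inner limit is nonzero for both signs, so $\cP_0^+\cP_0^-$ divides $\cP$. This cancels $1-t_2^2X$ in the outer limit. The only other factor of $\cP_{\max}$ which vanishes there is $\cP_1^{\epsilon}$, and $\Delta$ vanishes exactly when $\epsilon=1$. All these zeros are simple. Since \eqref{eq:Abel} is finite and nonzero, $\cP_1^+$ divides $\cP$ and $\cP_1^-$ does not. Let $m^{\pm}\in\{0,1\}$ be the exponent of $\cP_2^{\pm}$ in $\cP$. Then \eqref{eq:Abel} reads
\[
C(\epsilon_1,\epsilon_2)=\frac{\cN(u)\,(1-\epsilon_1u)(1-\epsilon_2u)}{(1-X^2)^2(1-\epsilon X)(1-\epsilon X^2)\prod_{\pm}\prod_{i=1}^2\big((1\mp\epsilon_iu)(1\mp\epsilon_iu^3)\big)^{m^\pm}}.
\]
The coefficient of $u$ on the right is $\cN'(0)+(m^+-m^--1)(\epsilon_1+\epsilon_2)$. By \eqref{eq:C} it vanishes for all signs. Hence $m^+=1$, $m^-=0$, and by \eqref{eq:L factor},
\begin{equation}\label{eq:R and N}
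R=(1-X)^2\,\cN(u)\,L(s,\pi_v,r\otimes\chi_v).
\end{equation}

Now we determine $\cN$. We have shown that $\cN=\Gamma\,\Omega\,(1-X^2)^2\,\mathcal{Q}$, where
\[
\mathcal{Q}=\cD_{\epsilon_1,\epsilon_2}(u)\,(1-\epsilon u^2)(1-\epsilon u^4)(1-\epsilon_1u^3)(1-\epsilon_2u^3).
\]
So $\mathcal{Q}$ is a polynomial of degree at most $24$ which does not depend on the signs. Varying them, we see that it is divisible by $(1-u^2)(1-u^8)(1-u^6)^2$, which has degree $22$. Averaging over them gives $\mathcal{Q}=1+O(u^3)$. The remaining factor is therefore $1+u^2$, and
\[
(1-X)^2\,\cN=\Gamma\,\Omega\,[1,0]^2[2,0]^3[3,0]^2[4,0]=d(s,\chi_v)^{-1}.
\]
Together with \eqref{eq:R and N} this proves the theorem.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:independent}]
Choose a generic cuspidal $\pi$ which is tempered at almost all places. One may take a constituent of the theta lift from $\mathrm{GO}(2,2)$ of two distinct dihedral representations with the same central character \cite{HPS}. Choose $\xi$ such that $\chi^{2520}$ is ramified at some finite place. By Proposition~\ref{proposition:Eisenstein}, the global integral is holomorphic on $\Re(s)\geq1/2$ for all data. Let $S$ be a finite set outside which all places are good and all data are unramified. By Lemma~\ref{lemma:local data}, choose data at $S$ with an entire nonzero local integral $Z_S(s)$. Then
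\[
Z(s)=Z_S(s)\prod_{v\notin S}R_v(t_v,u_v),\qquad\Re(s)\gg0,
\]
is not identically zero.

For a finite set $S'$ disjoint from $S$, we can change the data at $S'$ to make those local integrals equal to $1$. So $Z(s)/\prod_{v\in S'}R_v$ is also holomorphic on $\Re(s)\geq1/2$. There $|u_v|<1$, and since $t_v$ is unitary, $\cP(t_v,u_v)\neq0$. Thus $Z(s)$ vanishes at the zeros of $\prod_{v\in S'}\cN(t_v,u_v)$ in this half-plane, counted with multiplicity.

By the convergence assertion of Theorem~\ref{theorem:unfolding}, there is $c$ such that $|R_v-1|<1$ on $\Re(s)\geq c$ for almost all $v$. Also $u_v$ has period $4\pi i/\log q_v$. So if $\cN(t_v,u_v)$ had a zero with $\Re(s)\geq1/2$ for infinitely many $v$, then $Z(s)$ would have infinitely many zeros in a compact rectangle. This is impossible. Hence for almost all $v$, $\cN(t_v,u)$ has no zero in the disc $|u|\leq q^{-1/4}$.

For such $v$ and any $t$, the rational function $\cN(t,u)/\cN(t_v,u)$ has no pole in this disc. By \eqref{eq:local FE} it is invariant under $u\mapsto q^{-1/2}u^{-1}$. So it has no pole on the Riemann sphere. It is therefore constant, and equal to its value $1$ at $u=0$.
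\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:GK}]
Let $\eta=3e_7+e_8$. The roots orthogonal to $\eta$ are those of $D$. Factor $V^-=V_+V_0V_-$ according to the sign of $\ip{\eta}{\alpha}$. The roots of $N_M$ are nonnegative on $\eta$, so $V_-=V\cap U_{-\eta}$. The roots of $U_{-\kappa}\cap L$ are negative on $\eta$, so $V_+=U_{-\kappa}\cap U_\eta$. Also $V_+V_0\subset V_2$.

We first remove $V_-$ by an exchange of roots \cite{GRS}, organized as in \cite{GGS}. For $x>0$, let $V(x)$ be the unipotent group whose roots satisfy $\ip{h+x\eta}{\alpha}>1$. The formula for $\psi_V$ defines a character of $V(x)$. For large $x$, this is the maximal unipotent subgroup $U_\eta(V\cap D)$, and
\[
\mathcal{L}(f)=\int_{V_0}\int_{V_+}\ell_p(f(v_+v_0))\,\psi_V^{-1}(v_0)\,dv_+\,dv_0
\]
is $(V(x),\psi_V)$-equivariant. For small $x$ we have $V(x)=V_2\exp\g_1^+$.

At a value $x$ where the group changes, let $\mathfrak{w}^{\pm}$ be spanned by the root spaces with $\ip{h+x\eta}{\alpha}=1$ and $\pm\ip{\eta}{\alpha}>0$. Just above $x$ the group is $V(x)\exp\mathfrak{w}^+$, and just below it is $V(x)\exp\mathfrak{w}^-$. Integration over $\mathfrak{w}^-$ turns an equivariant functional $\mathcal{L}'$ for the first group into one for the second. For $y\in\mathfrak{w}^-$ and $y'\in\mathfrak{w}^+(\mathcal{O})$,
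\[
\mathcal{L}'(\exp(y)f^0)=\mathcal{L}'(\exp(y)\exp(y')f^0)=\psi(\ff([y,y']))\,\mathcal{L}'(\exp(y)f^0).
\]
The space $\mathfrak{w}^-$ has positive weight. So by $\mathfrak{sl}_2$-theory the pairing has no kernel in $\mathfrak{w}^-$, and this remains true modulo $\varpi$ at a good place. Hence only integral $y$ contribute, and the value at $f^0$ is unchanged.

As $x$ decreases, these integrations exhaust $V_-\cap V_2$. The last one, over $\g_1^-$, is confined to integral points by $\Phi^0$. Thus $b_p^\infty=\mathcal{L}(f^0)$.

The integral over $V_+$ is the standard intertwining operator between two parabolic subgroups with Levi subgroup $M_0$. By the Gindikin--Karpelevich formula for covers \cite{KP,Gao}, $\mathcal{L}(f^0)=\Gamma\cdot\cD(\ell_p)$ with
\[
\Gamma=\prod_{\ip{\kappa}{\alpha}>0>\ip{\eta}{\alpha}}\frac{1-q^{-1}\mathbf{x}(\alpha)}{1-\mathbf{x}(\alpha)}.
\]
A root with $(\ip{\kappa}{\alpha},\ip{\mu}{\alpha})=(k,-j)$ contributes $[k,j+1]/[k,j]$. The integral roots in the product are $-e_7-e_i$ for $i\leq3$ and $-e_8-e_i$ for $i\leq5$. They have
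\[
(k,j)=(2,3),\ (1,4),\ (1,3),\qquad(3,0),\ (2,1),\ (2,0),\ (1,1),\ (1,0).
\]
The half-integral ones have seventh coordinate $-\frac12$ and first five coordinates $n_i-\frac12$, with $n_i\in\{0,1\}$. For given $n_i$ there are two of them. Together they contribute $[k,j+2]/[k,j]$, where
\[
k=4-3n_1-2n_2-2n_3-n_4-n_5>0,\qquad j=n_1+n_3+n_5.
\]
The resulting pairs $(k,j)$ are $(4,0)$, $(3,0)$, $(3,1)$, $(2,0)$, $(2,1)$ twice, $(1,0)$, $(1,1)$ three times, and $(1,2)$. Their product with the previous factors is the stated one.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:D6}]
The simple roots of $D$ outside $M_0$ are the $\alpha_j$ with $j\in\{1,3,5,6\}$, and $\ip{\kappa}{\alpha_j}=-1$. If the Iwasawa decomposition of $v\in V_0$ has torus part $y(\varpi)$, then
\begin{equation}\label{eq:y}
y\equiv-\sum_jn_j\alpha_j\pmod{\Z\alpha_2+\Z\alpha_4},\qquad n_j\geq0.
\end{equation}
The dependence of $f_D(v)$ on $u$ is through the factor $u^{\sum n_j}$. Twisting by unramified characters of $M_0$, we replace this factor with $\prod x_j^{n_j}$. Then $\cD(\ell')$ becomes a power series in four variables $x_j$.

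\emph{The degree.} We use the stability of Jacquet integrals \cite{CS}, in a quantitative form. Let $N_D=V\cap D$. Choose $\rho\in Y$ with $\ip{\rho}{\alpha_i}=1$ for all $i$, and put $N_1=\rho(\varpi)^{-1}N_D(\mathcal{O})\rho(\varpi)$. Let $\mathcal{I}_1\supset N_1$ be the same conjugate of the pro-$p$ Iwahori subgroup of $D$. Its lower triangular part lies in $K$. The character $\psi_V$ extends from $N_1$ to $\mathcal{I}_1$, trivially on that part. So the function
\[
g\mapsto\int_{N_1}\ell'(f_D(gn))\psi_V^{-1}(n)\,dn
\]
transforms by a character of $\mathcal{I}_1$ on the right. It vanishes outside $(P\cap D)\mathcal{I}_1=(P\cap D)N_1$. Indeed, every other double coset has a Weyl representative which conjugates some $N_{\alpha_i}$ into $U$. It follows that $\cD(\ell')$ is a fixed multiple of the value of this function at $1$. For $n\in N_1$, the torus part satisfies
\[
\ip{\kappa}{y}\leq\max_{w\in W_D}\ip{\kappa}{w\rho-\rho}=-\ip{\kappa}{h}=64.
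\]
So $\cD(\ell')$ is a polynomial of total degree at most $64$.

\emph{The divisors.} Under $M_0$, the $28$ root spaces of $U\cap D$ form four lines, eight planes and two spaces of dimension $4$. For the lowest roots $\alpha$, the values of $(\ip{\kappa}{\alpha},\ip{\mu}{\alpha})$ are as follows.
\[
\begin{array}{c|c|c}
\text{dimension}&\text{lowest roots}&\text{values}\\ \hline
2&e_3-e_1,\quad-e_4\pm e_6&(1,0)\\
2&e_5-e_1,\quad-e_2\pm e_6&(2,0)\\
2&-e_1-e_4,\quad-e_1-e_2&(4,1),\quad(5,1)\\
4&e_5-e_2,\quad-e_2-e_4&(1,-1),\quad(3,0)
\end{array}
\]
Each of these spaces generates with $M_0$ a Levi subgroup $D'$, in which $\alpha$ is a simple root. For a plane, $\alpha$ is adjacent to one of $\alpha_2,\alpha_4$, and otherwise it is adjacent to both. We show that $\cD(\ell')$ is divisible by $1-q^{-1}\mathbf{x}(\alpha)$ in all ten cases, and also by $1-\mathbf{x}(\alpha)$ in the last two. As polynomials in the $x_j$, these twelve factors are squarefree and pairwise coprime. At $x_j=u$ their product is $\Omega$.

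The Jacquet integral is a Whittaker functional for all values of the $x_j$. So it suffices to show that $f_D$ generates a non-generic representation, at a generic zero of each factor. At such a point the intertwining operators for the roots outside $D'$ are isomorphisms. Using them and the heredity of Whittaker models \cite{Ban}, we reduce to the spherical vector of $\widetilde{D}'$. Recall that $\mathbf{x}(\alpha_2)=\mathbf{x}(\alpha_4)=q$. If $\mathbf{x}(\alpha)=q$, the spherical vector lies in an exceptional representation of $\widetilde{D}'$, and \ref{E2} applies. Otherwise the values of $\mathbf{x}$ on the simple roots of $D'$ are $(q,1,q)$. The spherical vector is then the image, under a holomorphic intertwining operator, of the spherical vector for $(q^{-1},q,q)$. The latter lies in a representation induced from an exceptional representation of type $A_2$, which again is not generic.

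\emph{The terms of low degree.} The constant term comes from $v\in K$ and equals $\ell'(\theta^0)$. As in Lemma~\ref{lemma:semi-Whittaker}, $\ell'(y(\varpi)\theta^0)=0$ unless $\ip{y}{\beta_1}$ and $\ip{y}{\beta_4}$ are even. For $\ell'=\ell_0$, all four $\ip{y}{\beta_i}$ must be even. The roots $\alpha_2$ and $\alpha_4$ pair evenly with each $\beta_i$. For $\alpha_1,\alpha_3,\alpha_5,\alpha_6$, the parities of the pairings with $(\beta_1,\ldots,\beta_4)$ are
\[
(0,1,0,1),\qquad(1,1,0,1),\qquad(1,1,1,0),\qquad(1,0,1,0).
\]
By \eqref{eq:y}, $\cD(\ell')$ has no linear term, and $\cD(\ell_0)$ has no term $x_ix_j$ with $i\neq j$.

To find the coefficient of $x_j^2$, set the other three variables to $0$. This gives the Jacquet integral of the Levi subgroup with simple roots $\alpha_2,\alpha_4,\alpha_j$. By the first part of the proof, applied to this subgroup, it has degree at most $2$ if $j\neq3$, and at most $4$ if $j=3$. These are exactly the degrees of the factors found above which involve $x_j$ alone. So it is equal to their product, and $\cD(\ell_0)=\Omega+O(u^3)$.
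\end{proof}

\begin{remark}
The formula admits an independent check. Decompose the part of the Lie algebra of $U$ with $\ip{\kappa}{\alpha}=k$ under the principal $\SL_2$ of $M$. To each constituent of dimension $2i+1$, attach the factor $L(k(s-\frac12)+i+1,\chi^k)$. The product of these factors is the usual normalizing factor of the Eisenstein series, and it coincides with $d(s,\chi)$. The proof did not use this.
\end{remark}

\section{Holomorphy and bounds towards Ramanujan}\label{section:applications}
In this section $F$ is a number field and $\pi$ is a globally generic cuspidal representation of $\Sp_4(\A)$. The finite set $S$ contains $S_0$, the places which are not good, and the places where $\pi$ or $\xi$ ramifies.

\subsection{Holomorphy}
By Theorems~\ref{theorem:unfolding} and \ref{theorem:unramified}, for data which are unramified outside $S$,
\begin{equation}\label{eq:basic identity}
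d^S(s,\chi)\,Z(s)=L^S(s,\pi,r\otimes\chi)\prod_{v\in S}Z_v(s).
\end{equation}

\begin{theorem}\label{theorem:holomorphy}
Let $\Re(s_0)\geq1/2$ and assume $(\chi|\cdot|^{i\Im(s_0)})^{2520}\neq1$.
\begin{enumerate}[leftmargin=*]
\item The function $L^S(s,\pi,r\otimes\chi)$ is holomorphic at $s_0$.
\item Assume in addition that at some $v_0\in S$ we have $\chi_{v_0}=1$ and $\pi_{v_0}=\Ind_{B_H}^H(|\cdot|^{\sigma_1}\otimes|\cdot|^{\sigma_2})$, with $\sigma_1>\sigma_2>0$ and $s_0=2\sigma_1$. Then $L^S(s_0,\pi,r\otimes\chi)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{eq:d}, every factor of $d^S(s,\chi)$ is a Hecke $L$-function at an argument of real part at least $1$, and none has a pole at $s_0$. By Proposition~\ref{proposition:Eisenstein}, the left-hand side of \eqref{eq:basic identity} is holomorphic at $s_0$. By Lemma~\ref{lemma:local data}, each $Z_v$ can be made entire and nonzero at $s_0$. This proves (1).

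For (2), the Whittaker functions of $\pi_{v_0}$ are given by absolutely convergent Jacquet integrals. A change of variables gives, for $t=\gamma_1(b^2)$ and a vector $\phi$ in the induced representation,
\[
\mathcal{W}(t)=|b|^{4-2\sigma_1}k(b),\qquad k(b)=\int_{N_H}\phi(w_0n)\,\psi_H^{-1}(tnt^{-1})\,dn,
\]
where $w_0$ is the long Weyl element. The function $k$ is bounded and extends continuously to $b=0$. For suitable $\phi$ we have $k(0)\neq0$. If $\Psi(0)\neq0$, the integral \eqref{eq:Tate} converges for $\Re(s)>2\sigma_1$, and tends to infinity as $s$ decreases to $2\sigma_1$. Use these data at $v_0$ in \eqref{eq:basic identity}.
\end{proof}

\begin{remark}\label{remark:ramified xi}
In Theorem~\ref{theorem:holomorphy} we may omit from $S$ a good place $v\notin S_0$ where $\pi$ and $\chi$ are unramified but $\xi$ is not. Indeed, $\tau$ and $\Theta_v$ are unchanged by quadratic twists, so $I_v(s)$ depends only on $\chi_v$.
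\end{remark}

We will use the descent of Ginzburg, Rallis and Soudry \cite{GRS}: a self-dual cuspidal representation of $\GL_5(\A)$ with trivial central character is the functorial lift of a globally generic cuspidal representation of $\Sp_4(\A)$.

\begin{corollary}\label{corollary:divisibility}
Let $\Pi$ be a self-dual cuspidal representation of $\GL_5(\A)$ and let $S$ be sufficiently large. Every pole of $L^S(s,\Pi,\Sym^2)/\zeta_F^S(s)$ with $\Re(s)\geq1/2$ is a real zero of $\zeta_F$.
\end{corollary}
\begin{proof}
Twisting $\Pi$ by its central character does not change $L^S(s,\Pi,\Sym^2)$. So we may assume that this character is trivial, and let $\pi$ be the descent. The quotient is then $L^S(s,\pi,r)$. By Theorem~\ref{theorem:holomorphy} it has no non-real pole in the half-plane. There the numerator has no pole except a simple one at $s=1$, by \cite{BG1}.
\end{proof}

\begin{remark}
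If $\Pi_v$ is tempered for all $v\in S$, the functional equation shows that the quotient of the completed $L$-functions is entire, with the same possible exceptions. We make no claim about the completed quotient otherwise.
\end{remark}

\subsection{Bounds towards Ramanujan}
\begin{theorem}\label{theorem:Ramanujan}
Let $\pi_2$ be a unitary cuspidal representation of $\GL_2(\A)$. If its component at a place $v_0$ is non-tempered with exponent $\vartheta$, then $\vartheta\leq13/120$.
\end{theorem}
\begin{proof}
We follow the method of Duke and Iwaniec \cite{DI}, in the form given to it by Blomer and Brumley \cite{BB}. Put $\sigma=8\vartheta$ and suppose $\sigma>13/15$. By \cite{KSh}, $\sigma<1$.

Let $\Pi=\Sym^4\pi_2\otimes\omega_{\pi_2}^{-2}$, which is automorphic by \cite{Kim}. It is cuspidal, since otherwise $\pi_2$ is of solvable polyhedral type and hence tempered \cite{KSh}. It is self-dual with trivial central character, and we let $\pi$ be its descent. The exponents of $\Pi_{v_0}$ are $0$, $\pm2\vartheta$ and $\pm4\vartheta$. The lift preserves the Langlands data of generic representations at every place \cite{CKPS}. So $\pi_{v_0}$ is the irreducible principal series $\Ind_{B_H}^H(|\cdot|^{4\vartheta}\otimes|\cdot|^{2\vartheta})$.

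Fix $S$ containing $v_0$ and another finite place $v_1$, and write
\[
L^S(s,\pi,r)=\sum_{\mathfrak{n}}\lambda(\mathfrak{n})N\mathfrak{n}^{-s}.
\]
This series converges absolutely for $\Re(s)>1$. To see this, note that the eigenvalues of the Satake parameter $t_v$ of $\Pi_v$ are either all unitary or all positive. Hence $|\mathrm{tr}\,r(t_v^m)|\ll1+|\mathrm{tr}\,t_v^m|^2$, and we compare with $\log L^S(s,\Pi\times\Pi)$.

For $\chi=\xi^2$ we have $L^S(s,\pi,r\otimes\chi)=L^S(s,\Pi\otimes\xi,\Sym^2)/L^S(s,\chi)$. So it is a meromorphic function of finite order \cite{GL}. By \cite{Sh,CST} it satisfies the functional equation $s\mapsto1-s$, $\chi\mapsto\chi^{-1}$, with the local Artin factors $\gamma_v(s,\chi_v)$ of a $14$-dimensional representation twisted by $\chi_v$.

\emph{Test functions.} For $v\in S$, let $\omega_v$ be a character of the maximal compact subgroup of $F_v^*$. We take it to be trivial for $v\neq v_1$, and require $\omega_{v_1}(-1)=1$ and $\omega_{v_1}^{2520}\neq1$. Choose smooth functions $\phi_v$ on $F_v^*$, transforming by $\omega_v^{-1}$, with the following properties.
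\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $v\neq v_0$, $\phi_v$ has compact support and $\phi_v(1)=1$.
\item $\phi_{v_0}(x)=|x|^{-\sigma}$ for small $x$, and $\phi_{v_0}(x)=0$ for large $x$.
\item If $\widehat\phi_v(s,\chi_v)$ is the Mellin transform, then $\gamma_v(s,\chi_v)\widehat\phi_v(s,\chi_v)$ is holomorphic on $\Re(s)\leq1/2$.
\end{enumerate}
Condition (c) amounts to finitely many linear conditions. They can be met by adding a compactly supported function which vanishes at $1$.

Let $\fq\notin S$ be a prime of large norm $q$. Let $\phi_\fq$ be the characteristic function of $\pm1+\fq$, minus $2/(q-1)$ times that of $\mathcal{O}_\fq^*$. Giving $\mathcal{O}_\fq^*$ volume $1$, its Mellin transform is $2/(q-1)$ on even characters of conductor $\fq$, and $0$ on all others. At the remaining primes $\mathfrak{p}$, put $\phi_{\mathfrak{p}}(x)=\lambda(\mathfrak{p}^{\mathrm{ord}\,x})$, which is $0$ for $\mathrm{ord}\,x<0$.

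For $v\in S\cup\{\fq\}$, define $\phi_v^\vee$ by $\widehat{\phi_v^\vee}(1-s,\chi_v^{-1})=\gamma_v(s,\chi_v)\widehat\phi_v(s,\chi_v)$ on $\Re(s)\leq1/2$. Elsewhere put $\phi_v^\vee=\phi_v$. For $v\in S$, condition (c) gives $\phi_v^\vee(x)\ll_c|x|^{-c}$ for every $c\geq1/2$. At $\fq$ we have $\gamma_\fq=q^{14(1/2-s)}\varepsilon(\chi_\fq)^{14}$, where $\varepsilon(\chi_\fq)$ is a normalized Gauss sum. So $\phi_\fq^\vee$ is supported on $\mathrm{ord}\,x=-14$, and there
\begin{equation}\label{eq:Deligne}
|\phi^\vee_\fq(x)|=\frac{2q^{-7}}{q-1}\Big|\sum_{\chi_\fq}\varepsilon(\chi_\fq)^{14}\chi_\fq(x)\Big|\ll q^{-15/2}.
\end{equation}
The sum is over the even characters of conductor $\fq$ with $\chi_\fq(\varpi)=1$, and the estimate is Deligne's bound for hyper-Kloosterman sums \cite{Del}.

Put $\phi=\otimes\phi_v$ and $\phi^\vee=\otimes\phi_v^\vee$.

\begin{claim}\label{claim:Voronoi}
For every id\`ele $y$,
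\[
\sum_{a\in F^*}\phi(ay)=|y|^{-1}\sum_{a\in F^*}\phi^\vee(ay^{-1}).
\]
\end{claim}

Granting this, take $y\in F_{v_0}^*$ with $|y|=\mathsf{Y}^{-1}$ and $\mathsf{Y}$ large. Write $\lambda(a)$ for the value of $\lambda$ on the part of $(a)$ prime to $S$ and $\fq$. Suppose $g_v(x)\ll\min(|x|^{-1},|x|^{-2})$ for $v\in S$. Then for $0<\delta<1$, $n\in\Z$ and $y'\in F_{v_0}^*$,
\begin{equation}\label{eq:trivial bound}
\sum_{\mathrm{ord}_\fq a=n}|\lambda(a)|\prod_{v\in S}|g_v((ay')_v)|\ll_\delta(|y'|q^n)^{-1-\delta}.
\end{equation}
Indeed, $|x|^{1+\delta}g_v(x)$ decays exponentially in $|\log|x||$. So the product of these functions has a bounded sum over any coset of the $S$-units, and \eqref{eq:trivial bound} follows from the product formula and the convergence of $\sum|\lambda(\mathfrak{n})|N\mathfrak{n}^{-1-\delta}$.

By \eqref{eq:Deligne} and \eqref{eq:trivial bound}, the right-hand side in Claim~\ref{claim:Voronoi} is $O(q^{13/2+14\delta})$. On the left, the second summand of $\phi_\fq$ contributes $O(\mathsf{Y}^{1+\delta}/q)$. In the first summand, $a=\pm1$ contribute $2\mathsf{Y}^\sigma$. Therefore
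\[
\mathsf{Y}^\sigma\ll q^{13/2+14\delta}+\frac{\mathsf{Y}^{1+\delta}}{q}+\sum_{\substack{a\neq\pm1\\ a^2\equiv1\ (\fq)}}|\lambda(a)|\prod_{v\in S}|\phi_v((ay)_v)|.
\]
Average over the primes $\fq$ with $\mathsf{Q}\leq q\leq2\mathsf{Q}$, where $\mathsf{Q}=\mathsf{Y}^{2/15}$. In the last sum, $a^2-1$ is a nonzero $S$-integer with $\prod_{v\in S}|a^2-1|_v\ll\mathsf{Y}^2$. So each $a$ occurs for $O(1)$ of these primes. By \eqref{eq:trivial bound}, the average of the sum is $O(\mathsf{Y}^{1+\delta}\mathsf{Q}^{-1}\log\mathsf{Q})$. Since $\mathsf{Q}^{13/2}=\mathsf{Y}/\mathsf{Q}=\mathsf{Y}^{13/15}$, we obtain
\[
\mathsf{Y}^\sigma\ll_\delta\mathsf{Y}^{13/15+2\delta}.
\]
For small $\delta$ this contradicts $\sigma>13/15$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:Voronoi}]
We compare the Mellin transforms of the two sides on $F^*\backslash\A^*$. Both vanish at a unitary character $\chi$, unless it has the prescribed behavior on the units at every place. Such a character has $\chi_v(-1)=1$ for all $v$. So it is trivial on the $2$-torsion of $F^*\backslash\A^*$, and is therefore a square. Moreover $\chi^{2520}$ is ramified at $v_1$.

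Put $S'=S\cup\{\fq\}$. By the functional equation, the two Mellin transforms are the restrictions to $\Re(s)>1$ and to $\Re(s)<0$ of the single function
\[
L^{S'}(s,\pi,r\otimes\chi)\prod_{v\in S'}\widehat\phi_v(s,\chi_v)=L^{S'}(1-s,\pi,r\otimes\chi^{-1})\prod_{v\in S'}\gamma_v(s,\chi_v)\widehat\phi_v(s,\chi_v).
\]
By Theorem~\ref{theorem:holomorphy}~(1), Remark~\ref{remark:ramified xi} and condition (c), the right-hand side is holomorphic on $\Re(s)\leq1/2$. On $\Re(s)\geq1/2$, the only possible poles of the left-hand side are the simple poles of $\widehat\phi_{v_0}$. They lie at the points $s=\sigma+i\nu$ with $\chi_{v_0}|\cdot|^{i\nu}=1$. There the $L$-function vanishes, by Theorem~\ref{theorem:holomorphy}~(2) applied to $\chi|\cdot|^{i\nu}$.

So the function is entire and of finite order. It decays rapidly on the lines $\Re(s)=2$ and $\Re(s)=-1$, hence between them by the Phragm\'en--Lindel\"of principle. Shifting the contour in the Mellin inversion formula gives the identity.
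\end{proof}

\end{document}
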